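\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Div}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\bn}{\mathbf n}
\newcommand{\X}{\mathbb X}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\se}{\mathsf e}
\newcommand{\su}{\mathsf u}

\begin{document}

\title[Perfectly elastic shells with critical data]{Perfectly elastic shells in a viscous fluid: critical data, uniqueness of weak solutions and absence of contact}
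\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the incompressible Navier--Stokes equations in a domain bounded by a shell without structural damping. We prove local existence and uniqueness for fluid velocities in the scaling-critical space $H^{n/2-1}$, $n=2,3$, and show that the solution is strong at all positive times.

In two dimensions this is the energy space. Hence finite-energy weak solutions are unique and regular for as long as the geometry does not degenerate. For a plate above an arbitrary smooth bottom, and for a convex shell around a rigid core, it never does. In the unforced flat channel the gap is bounded from below uniformly in time, and every finite-energy solution comes to rest exponentially fast.
\end{abstract}

\maketitle

\section{Introduction}

A perfectly elastic shell has no friction of its own. When it bounds a viscous fluid, any damping or smoothing has to reach it across an interface whose position is unknown. Breit, Mensah, Schwarzacher and Su \cite{BMSS} recently showed that this suffices to obtain strong solutions. Their solutions exist for a short time in three dimensions, and up to a possible self-intersection in two. Two questions remain.
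\begin{itemize}
\item \textbf{The data.} In \cite{BMSS} the initial displacement, shell velocity and fluid velocity lie in $H^4\times H^2\times H^2$. For the Navier--Stokes equations alone, the critical Sobolev spaces are $L^2$ in 2D and the Fujita--Kato space $H^{1/2}$ in 3D \cite{FK}. Can they be reached for the coupled system?
\item \textbf{The lifespan.} When can the geometric alternative in the 2D theorem be dropped?
\end{itemize}
We answer the first question affirmatively for general shells. We remove the alternative for plates and convex shells that face a rigid wall.

\subsection{Bibliographical review}
Weak solutions without structural damping were constructed in \cite{G} for plates, in \cite{LR} for shells, and in \cite{CGH} for beams, allowing for contact. What is known beyond existence depends on the dimension.

\textbf{3D models.} Visco-elastic shells are treated in \cite{BMSS0}. For a perfectly elastic structure with inertia, the only local theory known to us is that of \cite{BMSS}.

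\textbf{2D models.} Grandmont and Hillairet \cite{GH} proved global regularity and excluded contact for a damped beam. For the undamped beam, Badra and Takahashi \cite{BT} obtained local strong solutions from resolvent estimates. Schwarzacher and Su \cite{ScSu} obtained strong solutions up to contact.

The strongest result so far is due to Liu \cite{Liu}. For a flat beam above a flat bottom and data in $H^3\times H^1\times H^1$, he proves that there is a unique global strong solution and that it gains regularity at positive times. His lower bound for the gap decays exponentially in time.

Uniqueness of weak solutions appears to have been open even for the flat beam. Schwarzacher and Sroczinski \cite{SS} prove it provided the time derivative of one fluid velocity acts boundedly on test functions that need not be solenoidal. They also explain why the earlier argument of \cite{GGP} needs a condition of this kind.

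\subsection{The system of PDEs}
Let $n\in\{2,3\}$ and $\omega=(\R/2\pi\mathbb Z)^{n-1}$. Let $\Omega$ be a smooth bounded domain in $\R^n$ or in the periodic channel $\omega\times\R$. One component of $\partial\Omega$ is elastic. It is parametrised by a smooth embedding $\varphi$ of $\omega$ and has outer unit normal $\bn(y)$. The rest of the boundary, $\Gamma_0$, is rigid; in \cite{BMSS} it is empty. A displacement $\eta$ moves the shell to $\varphi_\eta=\varphi+\eta\bn$ and the fluid domain to $\Omega_\eta$. With all physical constants equal to one, the equations are
\begin{equation}\label{sys}
\left\{\begin{aligned}
&\partial_tu+(u\cdot\nabla)u-\Delta u+\nabla p=f,\quad \Div u=0&&\text{in }\Omega_{\eta(t)},\\
&\partial_t^2\eta+\Delta_y^2\eta=g-\bn\cdot\big((2\varepsilon(u)-p\,\mathbb I)\circ\varphi_\eta\big)\nu_\eta&&\text{on }\omega,\\
&u\circ\varphi_\eta=\partial_t\eta\,\bn\ \text{ on }\omega,\qquad u=0\ \text{ on }\Gamma_0,\\
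&(\eta,\partial_t\eta,u)|_{t=0}=(\eta_0,\eta_*,u_0).
\end{aligned}\right.
\end{equation}
Here $\varepsilon(u)$ is the symmetric gradient, and $\nu_\eta$ is the outer normal of the deformed shell times its surface element. The following is a short form of Theorems \ref{thm:loc}--\ref{thm:wall}.

\begin{theorem}\label{thm:short}
\begin{enumerate}
\item[(a)] \emph{(Critical data, 3D.)} Compatible data $(\eta_0,\eta_*,u_0)\in H^{5/2}\times H^{1/2}\times H^{1/2}$ give rise to a unique local solution. It is strong for $t>0$.
\item[(b)] \emph{(Finite energy, 2D.)} Compatible data in $H^2\times L^2\times L^2$ give rise to exactly one weak solution. It is strong for $t>0$ and exists until the geometry degenerates.
\item[(c)] \emph{(No contact, 2D.)} For a plate above a smooth bottom, or a convex shell around a rigid core, this solution is global. In the unforced flat channel the gap stays above a positive constant and the energy decays exponentially.
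\end{enumerate}
\end{theorem}

Parts (a) and (b) lower the regularity required in \cite{BMSS} by $3/2$ and $2$ derivatives, respectively. Parts (b) and (c) go beyond \cite{Liu} in the data, the uniqueness class, the geometry and the long-time behaviour. We do not exclude contact of a shell with itself, and we obtain no global result in 3D.

\subsection{Strategy of the proof}
\begin{enumerate}
\item[1)] We change variables so that the velocity lies in a fixed solenoidal space and the shell operator has constant coefficients. The pressure disappears, and the geometry enters only through the coefficients of the fluid part.
\item[2)] A difference estimate produces $\partial_tu$ paired with a field that is not an admissible test function. This is the obstruction in \cite{SS}. We split the time derivative into two halves, as is classical for parabolic equations \cite{LM}. The main linear fact is that the \emph{fluid} velocity has half a time derivative in $L^2$, although the shell is undamped. It follows from a resolvent estimate; such estimates were used for the undamped beam in \cite{BT}. The geometric terms turn out to be subcritical, so existence, uniqueness and smoothing all follow by perturbation.
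\item[3)] To exclude contact we use the distance test of \cite{GH}. The idea of regularising it by a height-dependent elliptic equation is due to Liu \cite{Liu}, who uses a second-order equation on the scale $h^{2/3}$. We use a fourth-order equation on the scale $h^{3/4}$. In the flat case every error term then carries a factor of the fluid dissipation, which makes the bound uniform in time.
\end{enumerate}

\section{Preliminaries \& main results}

\subsection{Conventions}
We write $H^s=W^{s,2}$, and $L^pX$ or $H^sX$ for spaces of $X$-valued functions of time. The subscript $\circ$ means zero mean on $\omega$. The spaces $L^2_{\Div}$ and $H^1_{0,\Div}$ are the closures of the smooth compactly supported solenoidal fields. We set $\delta_sv=v(\cdot+s)-v$. For $0<\alpha<1$, the squared seminorm of $H^\alpha(\R;X)$ is $\int_0^\infty\|\delta_sv\|_{L^2X}^2s^{-1-2\alpha}ds$.

Let $\Lambda(y,s)=\varphi(y)+s\bn(y)$, and let $j(y,s)$ be its Jacobian, signed so that $j(y,0)>0$. We call $\eta\in C(\omega)$ \emph{admissible} if it can be joined to $0$ by a continuous path along which
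\begin{equation}\label{adm}
\varphi_\eta\text{ is injective},\qquad \varphi_\eta(\omega)\cap\Gamma_0=\emptyset,\qquad j(\cdot,\eta)>0 .
\end{equation}
Then $\Lambda$ is a diffeomorphism near the graph of $\eta$, so admissibility is an open condition. The domain $\Omega_\eta$ is bounded by $\Gamma_0$ and $\varphi_\eta(\omega)$, and lies on the side $s<\eta$. The displacements with $\|\eta\|_{L^\infty}<L$ considered in \cite{BMSS} are admissible.

\subsection{The main results}
The force $f$ is defined on the ambient space. Throughout we assume that, on bounded time intervals,
\[
f\in L^2H^1\cap H^1L^2,\qquad g\in H^1L^2 .
\]
The initial data satisfy the following condition.
\begin{itemize}
\item[(D)] $\eta_0\in H^{n/2+1}(\omega)$ is admissible and $\eta_*\in H^{n/2-1}(\omega)$.

If $n=2$, then $u_0\in L^2(\Omega_{\eta_0})$ is solenoidal. Its normal trace is that of $\eta_*\bn$ on the shell and vanishes on $\Gamma_0$.

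If $n=3$, then $u_0=u_0^1+u_0^2$. Here $u_0^1\in H^1(\Omega_{\eta_0})$ is solenoidal with boundary values $\eta_*\bn$ and $0$, and $u_0^2$ lies in the Fujita--Kato space $[L^2_{\Div},H^1_{0,\Div}]_{1/2}$.
\end{itemize}

\begin{definition}\label{def:weak}
A \emph{weak solution} on $[0,T]$ is a pair $(\eta,u)$ with the following properties.
\begin{enumerate}
\item[(i)] $\eta\in L^\infty H^2\cap W^{1,\infty}L^2$, $\eta(0)=\eta_0$, and $\eta(t)$ is admissible for all $t\in[0,T]$. The field $u\in L^\infty L^2\cap L^2H^1$ is solenoidal and satisfies the boundary conditions in \eqref{sys}.
\item[(ii)] If $n=3$, then in addition $\eta\in L^\infty H^{5/2}\cap H^1H^1$ and $u\in L^4H^1$.
\item[(iii)] Let $\xi\in L^\infty H^2\cap H^1L^2$, and let $\Phi\in L^\infty W^{1,4}$ be solenoidal with $\partial_t\Phi\in L^2L^2$, $\Phi\circ\varphi_\eta=\xi\bn$ and $\Phi|_{\Gamma_0}=0$. If both vanish near $t=T$, then
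\begin{multline*}
\int_0^T\!\!\int_{\Omega_\eta}\big(-u\cdot\partial_t\Phi-u\otimes u:\nabla\Phi+2\varepsilon(u):\varepsilon(\Phi)-f\cdot\Phi\big)\\
+\int_0^T\!\!\int_\omega\big(-\eta_t\xi_t+\Delta\eta\,\Delta\xi-g\xi\big)=\int_{\Omega_{\eta_0}}u_0\cdot\Phi(0)+\int_\omega\eta_*\xi(0).
\end{multline*}
\end{enumerate}
The solution is \emph{strong} on an interval if there
\[
\eta\in W^{2,\infty}L^2\cap W^{1,\infty}H^2\cap L^\infty H^4,\qquad \partial_tu\in L^\infty L^2,\qquad u\in L^\infty H^2,
\]
and \eqref{sys} holds a.e.\ with some $p\in L^\infty H^1$.
\end{definition}

For $n=2$ this is the usual finite-energy class. No energy inequality is assumed, and $\eta_t\in L^2H^{1/2}$ by the trace theorem. Our notion of strong solution is that of \cite{BMSS}, and strong solutions are weak solutions. The energy is
\[
E=\tfrac12\|u\|_{L^2(\Omega_\eta)}^2+\tfrac12\|\eta_t\|_{L^2}^2+\tfrac12\|\Delta\eta\|_{L^2}^2 .
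\]

\begin{theorem}\label{thm:loc}
Let $n\in\{2,3\}$ and assume (D). There is a weak solution on some interval $[0,T]$, $T>0$. Two weak solutions agree on their common interval of definition. Every weak solution on $[0,T]$ is strong on compact subintervals of $(0,T)$, and for $t<T$
\begin{equation}\label{energy}
E(t)+2\int_0^t\!\!\int_{\Omega_\eta}|\varepsilon(u)|^2=E(0)+\int_0^t\Big(\int_{\Omega_\eta}f\cdot u+\int_\omega g\,\eta_t\Big).
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:2D}
Let $n=2$, assume (D), and let $[0,T^*)$ be the maximal interval of existence. If $T^*<\infty$, then $\eta(t)$ converges in $C^1(\omega)$, as $t\uparrow T^*$, to a displacement that violates \eqref{adm}.
\end{theorem}

For the last result we assume that the shell faces a wall.
\begin{itemize}
\item[(W)] There is a smooth function $b<0$ on $\omega$ such that $\Lambda$ is a diffeomorphism of $\{s\ge b(y)\}$ onto its image, and $\Omega=\Lambda(\{b(y)<s<0\})$.
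\end{itemize}
This covers a plate above any smooth periodic graph. It also covers a convex closed shell around a rigid core bounded by such a normal graph. For a circular shell, any smooth core that is strictly star-shaped about the centre is allowed.

\begin{theorem}\label{thm:wall}
Let $n=2$ and assume (D) and (W). Then $T^*=\infty$.

Suppose in addition that $\varphi(y)=(y,0)$, that $b$ is constant and that $f=0$, $g=0$. Then the gap $h=\eta-b$ satisfies, for all $t\geq0$,
\[
\min_\omega h(t)\ge c\Big(\int_\omega\frac{dy}{h(0)}\Big)^{-3},\qquad E(t)\le CE(0)e^{-t/C}.
\]
Here $c>0$ depends only on $E(0)$ and the mean of $h(0)$, and $C$ depends also on $\min h(0)$.
\end{theorem}

\subsection{Charts}\label{sec:chart}
Let $Y=H^{n/2+3/5}(\omega)\subset C^1(\omega)$, and let $\eta_0\in Y$ be admissible. Choose $d>0$ such that $\Lambda$ maps $\{|s-\eta_0|<3d\}$ diffeomorphically onto a set that avoids $\Gamma_0$. Take a smooth $\eta^*$, close to $\eta_0$ in $Y$, such that $\Omega^*=\Omega_{\eta^*}$ has the same volume as $\Omega_{\eta_0}$. Near the shell we use the coordinates $(y,\varsigma)$, $\varsigma=s-\eta^*(y)$. With $\kappa\in C_c^\infty(-d,d)$ equal to $1$ near $0$, put
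\[
\se\rho=\kappa(\varsigma)e^{\varsigma^2\Delta_y}\rho,\qquad \Psi=\mathrm{id}+\se(\eta-\eta^*)\,\bn,\qquad J=\det\nabla\Psi .
\]
The operator $\se$ maps $H^r(\omega)$ to $H^{r+1/2}(\Omega^*)$ for $r\ge-\frac12$. If $\|\eta-\eta^*\|_Y$ is below a threshold depending only on $\eta_0$ and $d$, then $|\partial_\varsigma\se(\eta-\eta^*)|\le\frac12$. In that case $\Psi:\Omega^*\to\Omega_\eta$ is a $C^1$-diffeomorphism. On the shell, $\nabla\Psi\,\bn=\bn$ and $J=j(\cdot,\eta)/j(\cdot,\eta^*)$.

Solutions conserve volume. Among displacements with the given volume, $\eta$ is a smooth function of its mean-free part $\zeta$. We let $\zeta$ range over a small ball $\cB\subset Y\cap L^2_\circ$, and choose $\eta^*$ so that the mean-free part $\zeta_0$ of $\eta_0$ is an interior point. With $j=j(\cdot,\eta)$, the derivative of $\eta$ in the direction $\rho$ is $\rho+c_\zeta(\rho)$, where $c_\zeta(\rho)=-\int j\rho/\int j$.

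Let $V$ consist of the solenoidal fields in $H^1(\Omega^*)$ that vanish on $\Gamma_0$ and are parallel to $\bn$ on the shell. Let $H$ be the closure of $V$ in $L^2$. We write $V_r=[H,V]_r\subset H^r(\Omega^*)$, with norm $\|\cdot\|_r$. The flux density
\[
\gamma v=j(\cdot,\eta^*)\,(v\circ\varphi_{\eta^*})\cdot\bn
\]
maps $V$ to $H^{1/2}_\circ$ and $H$ to $H^{-1/2}_\circ$, hence $V_r$ to $H^{r-1/2}_\circ$. The field $(-\partial_\varsigma\se\nabla_y\Delta_y^{-1}\xi,\ \se\xi)$ is solenoidal in the variables $(y,\varsigma)$. Its Piola transform to $\Omega^*$ defines a right inverse $\cE$ of $\gamma$, bounded from $H^r_\circ$ to $H\cap H^{r+1/2}$ for $r\geq-\frac12$, and from $H^{1/2}_\circ$ to $V$. Set
\[
\xi_\zeta v=\gamma v+c_\zeta(\gamma v),\qquad v^\sharp=v+\cE(j\,\xi_\zeta v-\gamma v),\qquad \cT_\zeta v=J^{-1}\nabla\Psi\,v^\sharp .
\]
The field $u_v=(\cT_\zeta v)\circ\Psi^{-1}$ is solenoidal in $\Omega_\eta$ and equals $(\xi_\zeta v)\bn$ on the shell. Every solenoidal $H^1$-field that vanishes on $\Gamma_0$ and is parallel to $\bn$ on the shell arises from exactly one $v\in V$. Indeed, $v=v^\sharp+\cE(\xi_\circ-\gamma v^\sharp)$, where $\xi_\circ$ is the mean-free part of $\gamma v^\sharp/j$.

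Until Section \ref{sec:2D}, a prime on $\cT$, $c$ or one of the forms below is a derivative with respect to $\zeta$. Let $\mathsf v_v=(\se(\xi_\zeta v)\bn)\circ\Psi^{-1}$ be the mesh velocity, and define
\begin{align*}
m_\zeta(v,\phi)&=\int_{\Omega_\eta}u_v\cdot u_\phi+|\omega|\,c_\zeta(\gamma v)c_\zeta(\gamma\phi),\qquad a_\zeta(v,\phi)=2\int_{\Omega_\eta}\varepsilon(u_v):\varepsilon(u_\phi),\\
b_\zeta(v,w,\phi)&=-\int_{\Omega^*}J\,\cT_\zeta w\cdot\cT'_\zeta[\gamma v]\phi-|\omega|\,c_\zeta(\gamma w)\,c'_\zeta[\gamma v](\gamma\phi)\\
&\quad+\int_{\Omega_\eta}\Big(\big((u_v-\mathsf v_v)\cdot\nabla\big)u_w-u_w\Div\mathsf v_v\Big)\cdot u_\phi,\\
\langle\ell_\zeta,\phi\rangle&=\int_{\Omega_\eta}f\cdot u_\phi+\int_\omega g\,\xi_\zeta\phi .
\end{align*}
The corresponding operators are $M_\zeta$, $A_\zeta$ and $B_\zeta(v,w)$. Since $u_v-\mathsf v_v$ vanishes on $\partial\Omega_\eta$, an integration by parts gives
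\begin{equation}\label{cancel}
b_\zeta(v,v,v)+\tfrac12m'_\zeta[\gamma v](v,v)=0 .
\end{equation}

\begin{lemma}\label{lem:forms}
The following hold uniformly for $\zeta\in\cB$.
\begin{enumerate}
\item[(a)] $m_\zeta(v,v)\approx\|v\|_0^2$, $\ a_\zeta(v,v)+m_\zeta(v,v)\approx\|v\|_1^2$, and
\[
|b_\zeta(v,w,\phi)|\lesssim\big(\|v\|_1\|w\|_{\frac{n-1}2}+\|v\|_{\frac{n-1}2}\|w\|_1\big)\|\phi\|_{\frac12}.
\]
In these norms the three forms depend smoothly on $\zeta\in Y$, with bounded derivatives.
\item[(b)] $\|\ell_\zeta\|_{V_{1/2}'}\lesssim\|f\|_{L^2}+\|g\|_{L^2}$ and $\|\ell_{\zeta_1}-\ell_{\zeta_2}\|_{V'_{1/2}}\lesssim(\|f\|_{H^1}+\|g\|_{L^2})\|\zeta_1-\zeta_2\|_Y$.
\item[(c)] $|m_\zeta'[\rho](v,\phi)|\lesssim\|\rho\|_{H^\alpha}\|v\|_{r_1}\|\phi\|_{r_2}$ whenever $(\alpha,r_1,r_2)$ is one of
\[
\big(\tfrac12,\tfrac12,\tfrac{n-1}2\big),\qquad\big(\tfrac n2,\tfrac12,0\big),\qquad\big(\tfrac{n+2}4,\tfrac n4,0\big).
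\]
The same holds for $m''_\zeta[\rho,\rho_1]$, with the extra factor $\|\rho_1\|_Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
The matrix $\nabla\Psi$ depends smoothly on $\zeta$ with values in $H^{n/2+1/10}(\Omega^*)$. This space is an algebra and multiplies $H^r(\Omega^*)$ for $0\le r\le1$. Likewise $j\in Y$ multiplies $H^{\pm1/2}(\omega)$. Together with Korn's inequality, this gives the claims in (a) on $m$ and $a$. For (b), use in addition $\|f\circ\Psi_1-f\circ\Psi_2\|_{L^2}\lesssim\|f\|_{H^1}\|\Psi_1-\Psi_2\|_{L^\infty}$.

Next, with $r_1,r_2$ in either order, we have
\[
\Big|\int K\cdot\cT'_\zeta[\rho]v\Big|\lesssim\|\rho\|_{H^\alpha}\|v\|_{r_1}\|K\|_{H^{r_2}} .
\]
Indeed, if the derivative falls on $J^{-1}\nabla\Psi$, it produces a factor controlled in $H^{\alpha-1/2}(\Omega^*)$. H\"older's and Sobolev's inequalities then apply, because $(\alpha-\frac12)+r_1+r_2=\frac n2$. If it falls on $v^\sharp$, we use $\cE:H^{-1/2}_\circ\to H$ and
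\[
\|\rho\xi\|_{H^{-1/2}(\omega)}\lesssim\min\big\{\|\rho\|_{H^{1/2}}\|\xi\|_{L^2},\ \|\rho\|_{H^{(n+2)/4}}\|\xi\|_{H^{-1/2}}\big\}.
\]
The derivatives of $J$ and $c_\zeta$ are handled in the same way. Further derivatives in directions from $Y$ only add multipliers. This proves (c) and bounds the first line of $b_\zeta$. The second line is bounded because $H^{(n-1)/2}\cdot H^{1/2}\subset L^2$ on $\Omega^*$.
\end{proof}

Let $W=\{\phi\in V:\gamma\phi\in H^2\}$ and $\cH=\{(v,\zeta)\in H\times H^2_\circ:\gamma v\in L^2\}$. For the pair $(\eta,u_v)$ we have $2E=m_\zeta(v,v)+\|\gamma v\|_{L^2}^2+\|\Delta\zeta\|_{L^2}^2$. The regularity in Definition \ref{def:weak} becomes
\begin{equation}\label{class}
U=(v,\zeta)\in L^\infty\cH,\qquad v\in L^{\frac4{4-n}}V,\qquad \zeta\in L^\infty H^{\frac n2+1}\cap H^1H^{\frac{n-1}2}.
\end{equation}

\begin{lemma}\label{lem:equiv}
As long as $\zeta(t)\in\cB$, the pair $(\eta,u_v)$ is a weak solution if and only if \eqref{class} holds, $U$ takes the initial value $U_0=(v_0,\zeta_0)$ determined by the data, and
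\begin{equation}\label{abs}
\zeta_t=\gamma v,\qquad \partial_t(M_\zeta v)+A_\zeta v+\gamma^*(\partial_t\gamma v+\Delta^2\zeta)=\ell_\zeta-B_\zeta(v,v)
\end{equation}
as $W'$-valued distributions. Every such $U$ is weakly continuous in $\cH$.
\end{lemma}

\begin{proof}
Insert $(\Phi,\xi)=(u_\phi,\xi_\zeta\phi)$ in Definition \ref{def:weak}(iii). We have
\[
\partial_t\Phi=(\cT_\zeta\phi_t+\cT_\zeta'[\gamma v]\phi)\circ\Psi^{-1}-(\mathsf v_v\cdot\nabla)\Phi .
\]
Integrating $u\cdot((u-\mathsf v_v)\cdot\nabla)\Phi$ by parts, we obtain \eqref{abs} tested with $\phi$.

It remains to compare the test classes. By \eqref{class}, $\nabla\Psi\in L^\infty W^{1,4}\cap H^1L^2$ and $\mathsf v_v\in L^2L^4$. Hence every smooth $\phi$ gives a test pair, and smooth fields are dense in $W$. Conversely, every test pair comes from some $\phi\in L^\infty V\cap H^1H$ with $\gamma\phi\in L^\infty H^2\cap H^1L^2$. Equation \eqref{abs} extends to such $\phi$ by density and Lemma \ref{lem:forms}.

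Finally, $M_\zeta v+\gamma^*\gamma v$ is continuous in $W'$ by \eqref{abs}, and $\zeta$ is continuous in $Y$. Since $U$ is bounded in $\cH$, it is weakly continuous.
\end{proof}

\section{Local theory in two and three dimensions}

Put $\sigma_n=(n-2)/4$. For $\sigma\in\{0,\sigma_n\}$ we work on the whole time axis with
\begin{gather*}
\X^\sigma=H^\sigma V\cap H^{\sigma+1/2}H,\qquad \F^\sigma=H^\sigma V'+H^{\sigma-1/2}H',\\
\A=\big\{\rho\in L^\infty H_\circ^{n/2+1}:\ \rho_t\in L^2H^{(n-1)/2}\big\}.
\end{gather*}
We abbreviate $\X=\X^{\sigma_n}$ and $\F=\F^{\sigma_n}$. Interpolation gives $\X^\sigma\subset H^{\sigma+(1-r)/2}V_r$. By Sobolev's embedding in time and duality,
\begin{equation}\label{emb}
\X^0\subset L^4V_{1/2},\quad \X^{1/4}\subset L^4V\cap L^8V_{3/4},\quad L^{4/3}V_{1/2}'\subset\F^0,\quad L^2V'_{1/2}\subset\F^{1/4}.
\end{equation}
Let $\nu_I(v)$ be the norm of $v$ in $L^{4/(4-n)}(I;V)\cap L^4(I;V_{(n-1)/2})$. It is finite in the class \eqref{class} and on $\X$, and it tends to zero as $I$ shrinks. Lemma \ref{lem:forms} and \eqref{emb} give
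\begin{equation}\label{Best}
\|\mathbf 1_IB_\zeta(v,w)\|_\F\lesssim\nu_I(v)\,\nu_I(w).
\end{equation}
The same holds for $B'_\zeta[\rho]$, with the extra factor $\|\rho\|_{L^\infty Y}$.

\subsection{The geometric terms}
Let $M_0,A_0$ be the operators at $\zeta_0$, and let $T\le1/10$. A \emph{short path} is a map $\tilde\zeta:\R\to\cB$ such that $\tilde\zeta-\zeta_0$ vanishes outside $[-5T,5T]$ and $\|\tilde\zeta-\zeta_0\|_\A\le R$. For such a path put
\[
\cK_{\tilde\zeta}v=-\partial_t\big((M_{\tilde\zeta}-M_0)v\big)-(A_{\tilde\zeta}-A_0)v .
\]

\begin{lemma}\label{lem:prod}
Let $\tilde\zeta$ be a short path, and let $\rho\in\A$ vanish outside $[-5T,5T]$. Then $\|\rho\|_{L^\infty Y}\lesssim T^{2/15}\|\rho\|_\A$, and for $\sigma\in\{0,\sigma_n\}$
\[
\|M'_{\tilde\zeta}[\rho]v\|_{H^{\sigma+1/2}H'}+\|A'_{\tilde\zeta}[\rho]v\|_{H^\sigma V'}\le C_RT^{1/60}\|\rho\|_\A\|v\|_{\X^\sigma}.
\]
In particular, $\cK_{\tilde\zeta}:\X^\sigma\to\F^\sigma$ has norm at most $C_RT^{1/60}$.
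\end{lemma}

\begin{proof}
Normalise $\|\rho\|_\A=1$ and write $s_T=\min(s,T)$. Young's inequality gives $\|\delta_s\rho\|_{L^qH^{(n-1)/2}}\le s^{1/2+1/q}$ for $q\ge2$. We interpolate with $L^\infty H^{n/2+1}$ and use that $\rho$ and $\rho(\cdot+10T)$ have essentially disjoint supports. For $0<\vartheta\le 1$ and $p\vartheta\geq2$ this yields
\[
\|\delta_s\rho\|_{L^pH^{n/2+1-3\vartheta/2}}\lesssim s_T^{\vartheta/2+1/p}.
\]
The choice $(\vartheta,p)=(\frac4{15},\infty)$ gives the bound in $L^\infty Y$. The choices $(\frac23,4)$, $(\frac56,\frac83)$ and $(\frac4{15},\frac{15}2)$ give
\[
\|\delta_s\rho\|_{L^4H^{n/2}}\lesssim s_T^{7/12},\qquad \|\delta_s\rho\|_{L^{8/3}H^{5/4}}\lesssim s_T^{19/24}\ \ (n=3),\qquad \|\delta_s\rho\|_{L^4Y}\lesssim s_T^{4/15}.
\]
In the last bound we used that the support of $\delta_s\rho$ has bounded measure. The same bounds hold for $\tilde\zeta$, with a factor $R$.

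In $\delta_s(M'_{\tilde\zeta}[\rho]v)$ the difference falls on $v$, on $\rho$ or on $\tilde\zeta$. Lemma \ref{lem:forms} therefore gives
\begin{equation}\label{diff}
\|\delta_s(M'_{\tilde\zeta}[\rho]v)\|_{L^2H'}\le C_R\big(T^{2/15}\|\delta_sv\|_{L^2H}+s_T^{7/12}\|v\|_{L^4V_{1/2}}\big).
\end{equation}
If $n=3$, the last term may be replaced by $s_T^{19/24}\|v\|_{L^8V_{3/4}}$, and similarly
\[
\|\delta_s(A'_{\tilde\zeta}[\rho]v)\|_{L^2V'}\le C_R\big(T^{2/15}\|\delta_sv\|_{L^2V}+s_T^{4/15}\|v\|_{L^4V}\big).
\]
The exponents $\frac7{12},\frac{19}{24},\frac4{15}$ exceed $\frac12,\frac34,\frac14$, respectively, by at least $\frac1{60}$. Integration in $s$ and \eqref{emb} bound the seminorms, and the $L^2$-norms in time are bounded directly. The last claim follows by integrating $M'$ and $A'$ along the segment from $\zeta_0$ to $\tilde\zeta$.
\end{proof}

\subsection{The linear problem}
We study
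\begin{equation}\label{lin}
\rho_t=\gamma w,\qquad \cP(w,\rho):=\partial_t(M_0w)+A_0w+\gamma^*(\partial_t\gamma w+\Delta^2\rho)=F .
\end{equation}

\begin{proposition}\label{prop:lin}
Let $F\in\F^\sigma$ be supported in $[-2,2]$. Then \eqref{lin} has a solution $(w,\rho)=\cR F$ on $\R$ with
\[
\|e^{-t}w\|_{\X^\sigma}+\|e^{-t}\rho\|_{H^{1/4}H^2}\lesssim\|F\|_{\F^\sigma},\qquad\text{and}\qquad \|e^{-t}\rho\|_\A\lesssim\|F\|_\F\ \text{ if }\sigma=\sigma_n.
\]
Any solution on a half-line $(-\infty,t_1)$ with $e^{-t}(w,\rho)\in L^2(V\times H^2)$ agrees there with $\cR F$. In particular, $\cR F$ vanishes before the support of $F$.
\end{proposition}

\begin{proof}
Let $\lambda=1+i\tau$ and $\|\phi\|_\lambda^2=\|\phi\|_1^2+|\lambda|\|\phi\|_0^2$, and let $\|\cdot\|_{\lambda,*}$ be the dual norm. Hats denote the Laplace transform at $\lambda$, and $k\ne0$ indexes Fourier coefficients on $\omega$. With $\xi=\gamma\hat w=\lambda\hat\rho$, the problem reads
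\begin{equation}\label{res}
\lambda m_{\zeta_0}(\hat w,\phi)+a_{\zeta_0}(\hat w,\phi)+|\omega|\sum_k\Big(\lambda+\frac{|k|^4}\lambda\Big)\xi_k\overline{(\gamma\phi)_k}=\langle\hat F,\phi\rangle,\qquad\phi\in W,
\end{equation}
where the forms are extended sesquilinearly. By the Lax--Milgram lemma there is a unique solution $\hat w\in W$. Let $N=\|\hat F\|_{\lambda,*}$.

\emph{The fluid.} Taking $\phi=\hat w$ and real parts gives $\|\hat w\|_1^2\lesssim N\|\hat w\|_\lambda$. Let $\xi^\flat$ be the part of $\xi$ with $|k|^2>|\lambda|$. Then
\[
\|\cE\xi^\flat\|_\lambda^2\lesssim\|\xi^\flat\|_{H^{1/2}}^2+|\lambda|\|\xi^\flat\|_{H^{-1/2}}^2\lesssim\|\hat w\|_1^2 .
\]
Now take $\phi=\hat w-\cE\xi^\flat$ and imaginary parts. Only frequencies with $|k|^2\le|\lambda|$ remain in the sum. For these, $\operatorname{Im}(\lambda+|k|^4/\lambda)=\tau(1-|k|^4/|\lambda|^2)$ is zero or has the sign of $\tau$. Hence $|\tau|\|\hat w\|_0^2\lesssim(N+\|\hat w\|_1)\|\hat w\|_\lambda$. The two bounds together give
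\begin{equation}\label{resest}
\|\hat w\|_\lambda\lesssim\|\hat F\|_{\lambda,*}.
\end{equation}
We multiply the square by $|\lambda|^{2\sigma}$ and integrate in $\tau$ to obtain the bound for $w$.

\emph{The shell.} Test \eqref{res} with $\cE\xi^1$ for arbitrary $\xi^1\in H^2_\circ$, and note that $\|\cE\xi^1\|_\lambda^2\lesssim\sum(|k|+|\lambda|/|k|)|\xi^1_k|^2$. By duality, and since $\|\lambda\hat\rho\|_{H^{1/2}}\lesssim\|\hat w\|_1$, we get
\[
\sum_k\mathsf W_k|\hat\rho_k|^2\lesssim N^2,\qquad \mathsf W_k=|k||\lambda|^2+\frac{|\lambda^2+|k|^4|^2}{|k|+|\lambda|/|k|}.
\]
Factorising $\lambda^2+|k|^4=(\lambda+i|k|^2)(\lambda-i|k|^2)$ shows that
\[
\mathsf W_k\gtrsim\begin{cases}|k|^7,&|\lambda|\le|k|^2/2,\\ |k|^3\big(|k|^2+(|\tau|-|k|^2)^2\big),&|k|^2/2\le|\lambda|\le2|k|^2,\\ |k||\lambda|^3,&|\lambda|\ge2|k|^2.\end{cases}
\]
Checking the three ranges, we find
\[
\mathsf W_k\gtrsim|\lambda|^{1/2}|k|^4,\qquad|\lambda|^{2\sigma}\mathsf W_k\gtrsim|\lambda|^2|k|^{1+4\sigma},\qquad\sup_k\int_\R\frac{|k|^{4+4\sigma}}{|\lambda|^{2\sigma}\mathsf W_k}\,d\tau<\infty .
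\]
The first two inequalities bound $e^{-t}\rho$ in $H^{1/4}H^2$ and in $H^1H^{1/2+2\sigma}$. The third, with Cauchy--Schwarz in $\tau$, bounds it in $L^\infty H^{2+2\sigma}$. For $\sigma=\sigma_n$ these are the norms of $\A$.

\emph{Uniqueness.} Mollify in time a solution of the homogeneous problem on a half-line. Its velocity then takes values in $W$ and is a test function, so its energy does not increase. The lower limit of the energy at $-\infty$ is zero. Hence the solution vanishes.
\end{proof}

We shall localise in time as follows. Let $U=(w,\rho)$ solve \eqref{lin} near the support of $\theta\in C_c^\infty(-2,2)$, and write $\dot\theta=d\theta/dt$. Then $(\theta w+\cE(\dot\theta\rho),\theta\rho)$ solves \eqref{lin} on $\R$ with right-hand side $\theta F+K$, where
\[
K=(M_0+\gamma^*\gamma)\big(\dot\theta w+\cE\partial_t(\dot\theta\rho)\big)+A_0\cE(\dot\theta\rho).
\]
Since $\dot\theta\rho\in L^2H^2\cap H^1L^2\subset H^{3/4}H^{1/2}$, it follows from \eqref{emb} that
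\begin{equation}\label{loc}
\|K\|_\F+\|\cE(\dot\theta\rho)\|_\X\le C_\theta\|U\|_{L^2(\operatorname{supp}\theta;\cH)}.
\end{equation}

The next lemma extends the initial state to negative times, so that $t=0$ can be treated as an interior point. Fix $\chi\in C_c^\infty(-2,2)$ with $\chi=1$ on $[-1,1]$.

\begin{lemma}\label{lem:past}
Under (D) there is $U^*=(v^*,\zeta^*)\in C([-2,2];\cH)$ with $U^*(0)=U_0$ and $\chi U^*\in\X\times\A$. It solves \eqref{lin} with $F=2\cdot\mathbf 1_{t<0}A_0v^*\in H^{\sigma_n}(-2,2;V')$.
\end{lemma}

\begin{proof}
Equip $\cH$ with the energy norm at $\zeta_0$. The homogeneous problem \eqref{lin} is dissipative, and its resolvent equation is solvable by the Lax--Milgram lemma. By the Lumer--Phillips theorem it generates a contraction semigroup $e^{t\mathcal A}$. The energy identity bounds the velocity in $L^2(0,3;V)$ by the $\cH$-norm of the datum. The domain $D(\mathcal A)$ consists of those $(v,\zeta)\in W\times H^2_\circ$ for which
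\[
|a_{\zeta_0}(v,\phi)+(\Delta\zeta,\Delta\gamma\phi)|\le C(\|\phi\|_0+\|\gamma\phi\|_{L^2}),\qquad\phi\in W.
\]

Let $n=3$. Then $\nabla\Psi\in H^2(\Omega^*)$, so $u_v\in H^2$ for $v\in W\cap H^2$. Integrating by parts in $a_{\zeta_0}$, we see that $(v^2,\xi,\zeta)\mapsto(v^2+\cE\xi,\zeta)$ maps
\[
L^2_{\Div}\times L^2_\circ\times H^2_\circ\to\cH,\qquad(H^2\cap H^1_{0,\Div})\times H^2_\circ\times H^4_\circ\to D(\mathcal A).
\]
On the smooth domain $\Omega^*$, the spaces $[L^2_{\Div},H^1_{0,\Div}]_{1/2}$ and $(L^2_{\Div},H^2\cap H^1_{0,\Div})_{1/4,2}$ coincide: both are the domain of the power $\frac14$ of the Stokes operator. The Piola transform preserves $L^2_{\Div}$ and $H^1_{0,\Div}$. So (D) implies $(\pm v_0,\zeta_0)\in(\cH,D(\mathcal A))_{1/4,2}$, and hence
\[
\int_0^1\|(e^{s\mathcal A}-1)(\pm v_0,\zeta_0)\|_\cH^2\,s^{-3/2}ds<\infty .
\]
Applying the $L^2V$-bound to time differences shows that both velocities lie in $H^{1/4}(0,2;V)$.

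In either dimension, let $U^*(t)=e^{t\mathcal A}U_0$ for $t\ge0$. For $t<0$ let $U^*(t)=(-\tilde v,\tilde\zeta)(-t)$, where $(\tilde v,\tilde\zeta)(t)=e^{t\mathcal A}(-v_0,\zeta_0)$. Time reversal changes only the sign of the viscous term, which gives the stated equation. Multiplication by $\mathbf 1_{t<0}$ is bounded on $H^{\sigma_n}$ because $\sigma_n<\frac12$. Proposition \ref{prop:lin} and \eqref{loc} now give $\chi U^*\in\X\times\A$.
\end{proof}

\begin{lemma}\label{lem:energy}
Let $\tilde\zeta$ take values in $\cB$. Suppose that, locally in time, $\tilde\zeta\in\A$, $w\in\X$, $\rho\in L^2H^2$, $\rho_t=\gamma w$ and
\[
\partial_t(M_{\tilde\zeta}w)+\gamma^*(\partial_t\gamma w+\Delta^2\rho)=F\in L^2V'+L^{4/3}V'_{1/2}.
\]
Then, in the sense of distributions,
\[
\frac12\frac d{dt}\big(m_{\tilde\zeta}(w,w)+\|\gamma w\|_{L^2}^2+\|\Delta\rho\|_{L^2}^2\big)=\langle F,w\rangle-\frac12m'_{\tilde\zeta}[\tilde\zeta_t](w,w)\in L^1_{\rm loc}.
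\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:prod}, $M_{\tilde\zeta}w\in H^{1/2}H'$ locally. Let $\Pi_N$ be the Fourier truncation on $\omega$ and $\theta$ a cut-off in time. We may then test with $\theta(w-\cE(1-\Pi_N)\gamma w)$, which tends to $\theta w$ in $\X^0$. The shell contributes $-\frac12\int\dot\theta(\|\Pi_N\gamma w\|^2+\|\Pi_N\Delta\rho\|^2)$. Moreover,
\[
\langle\partial_t(M_{\tilde\zeta}w),\theta w\rangle=\frac12\int\big(\theta\,m'_{\tilde\zeta}[\tilde\zeta_t](w,w)-\dot\theta\,m_{\tilde\zeta}(w,w)\big).
\]
This identity holds for smooth $w$, and both sides are continuous on $\X$ by Lemma \ref{lem:forms}(c) and \eqref{emb}. Let $N\to\infty$.
\end{proof}

\subsection{The contraction argument}
Let $\pi_T(t)=(T-|t-T|)_+$. If $U=(v,\zeta)\in\X\times\A$ and $\zeta(0)=\zeta_0$, then $\zeta\circ\pi_T$ is a short path for small $T$, and it equals $\zeta$ on $[0,T]$. Define
\[
\cN_T(U)=\cK_{\zeta\circ\pi_T}v+\mathbf 1_{(0,T)}\big(\ell_\zeta-B_\zeta(v,v)\big).
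\]
This vanishes for $t<0$. On $(0,T)$, the second equation in \eqref{abs} reads $\cP U=\cN_T(U)$. By Lemmas \ref{lem:forms} and \ref{lem:prod} and by \eqref{Best}, on bounded subsets of $\X\times\A$ we have
\begin{equation}\label{lip}
\|\cN_T(U_1)-\cN_T(U_2)\|_\F\le C\big(T^{1/60}+\nu_{(0,T)}(v_1)+\nu_{(0,T)}(v_2)\big)\|U_1-U_2\|_{\X\times\A},
\end{equation}
with $C$ independent of $T$. Likewise $\|\cN_T(\chi U^*)\|_\F\to0$ as $T\to0$.

\begin{proposition}\label{prop:exist}
Under (D) there is a weak solution on some interval $[0,T]$.
\end{proposition}

\begin{proof}
Consider $U\mapsto\chi(U^*+\cR\cN_T(U))$ on the closed set
\[
\{U\in\X\times\A:\ \|U-\chi U^*\|_{\X\times\A}\le\varrho,\ \zeta(0)=\zeta_0\}.
\]
On this set $\nu_{(0,T)}(v)\le\nu_{(0,T)}(v^*)+C\varrho$. Choose first $\varrho$ and then $T$ small. By \eqref{lip} and Proposition \ref{prop:lin}, the map is a contraction of the set into itself.

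The fixed point equals $U^*$ on $(-1,0)$ and solves \eqref{abs} on $(0,T)$. The equation holds across $t=0$, so the initial value is attained. Lemma \ref{lem:energy}, with $\tilde\zeta=\zeta\circ\pi_T$, shows that $U\in L^\infty\cH$ after decreasing $T$. Thus \eqref{class} holds.
\end{proof}

\subsection{Uniqueness}
The key point is that every weak solution lies in the space in which the contraction was carried out.

\begin{proposition}\label{prop:reg}
Let $U$ be a weak solution on $[0,T_1]$, continued by $U^*$ for $t<0$. Then $v$ belongs to $\X$ in a neighbourhood of every $t_0\in[0,T_1)$.
\end{proposition}

\begin{proof}
Shift $t_0$ to $0$, and take the chart and the frozen operators at $\eta(t_0)$. If $t_0=0$, let $\tilde\zeta=\zeta\circ\pi_T$. Otherwise let $\tilde\zeta=\zeta\circ\pi$, where $\pi$ is continuous, equals the identity on $[-2T,2T]$, vanishes outside $[-4T,4T]$, and is affine in between. In both cases $\tilde\zeta$ is a short path with $R$ independent of $T$. By \eqref{Best} and Lemma \ref{lem:past}, on $(-T,T)$ we have $\cP U=\cK_{\tilde\zeta}v+F$ with $F\in\F$.

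Take $\theta\in C_c^\infty(-T,T)$ equal to $1$ near $0$, and let $w=\theta v+\cE(\dot\theta\zeta)$. Note that $\theta\cK_{\tilde\zeta}v=\cK_{\tilde\zeta}(\theta v)+\dot\theta(M_{\tilde\zeta}-M_0)v$. Hence \eqref{loc} shows that, on $\R$,
\begin{equation}\label{wloc}
\cP(w,\theta\zeta)=\cK_{\tilde\zeta}w+\tilde F,\qquad\tilde F\in\F .
\end{equation}

\emph{Step 1: $w\in\X^0$.} Put $w_1=e^{-t}w$ and $G=(M_{\tilde\zeta}-M_0)w_1$. The Laplace transform of $w$ lies in $W$, because $\gamma w=\partial_t(\theta\zeta)$, and it solves \eqref{res}. So \eqref{resest} applies. For the Fourier transforms in time it gives
\[
|\lambda|\,\|\mathcal Fw_1(\tau)\|_0^2\le C|\lambda|\,\|\mathcal FG(\tau)\|_{H'}^2+N(\tau)^2,\qquad N\in L^2(\R),
\]
with $C$ independent of $T$. Multiply by $|\lambda|^{-1}\int_\epsilon^\infty|e^{is\tau}-1|^2s^{-2}ds$, which is bounded uniformly in $\epsilon>0$ and $\tau$, and integrate. In terms of the finite quantities $[w_1]_\epsilon^2=\int_\epsilon^\infty\|\delta_sw_1\|_{L^2H}^2s^{-2}ds$, we obtain $[w_1]_\epsilon\le C[G]_\epsilon+C_T$.

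Since $w_1\in L^\infty H\cap L^2V\subset L^4V_{1/2}$, estimate \eqref{diff} gives $[G]_\epsilon\le CT^{2/15}[w_1]_\epsilon+C_T$. For small $T$ we absorb the first term and let $\epsilon\to0$. This proves $w\in H^{1/2}H$.

\emph{Step 2: $w\in\X$.} By \eqref{wloc} and Proposition \ref{prop:lin}, $w$ is a fixed point of the affine map that sends $w$ to the velocity component of $\chi\cR(\cK_{\tilde\zeta}w+\tilde F)$. For small $T$ this map is a contraction on both $\X^0$ and $\X$, by Lemma \ref{lem:prod}. Its unique fixed point in $\X^0$ therefore lies in $\X$.
\end{proof}

\begin{proposition}\label{prop:uniq}
Two weak solutions with the same data coincide.
\end{proposition}

\begin{proof}
By weak continuity it suffices to show that solutions which agree up to a time $t_0$ agree a little longer. Shift $t_0$ to $0$. By Proposition \ref{prop:reg}, $U_1$ and $U_2$ are restrictions of elements of $\X\times\A$ on a short interval. Let $N_T$ be the infimum of the norms of all extensions of $(U_1-U_2)|_{(0,T)}$. It stays bounded as $T$ decreases.

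Suppose that $N_T>0$. Fix an extension $\tilde U_2$ of $U_2$, and choose an extension $\tilde U_1$ of $U_1|_{(0,T)}$ with $\|\tilde U_1-\tilde U_2\|\le2N_T$. The function $\mathbf 1_{t>0}(U_1-U_2)$ solves \eqref{lin} on $(-\infty,T)$ with $F=\cN_T(\tilde U_1)-\cN_T(\tilde U_2)$. So it equals $\cR F$ there. Proposition \ref{prop:lin} and \eqref{lip} give $N_T\le o(1)N_T$ as $T\to0$. Hence $N_T=0$ for small $T$.
\end{proof}

\subsection{Smoothing}

\begin{proposition}\label{prop:smooth}
A weak solution on $[0,T_1]$ is strong near every $t_0\in(0,T_1)$.
\end{proposition}

\begin{proof}
Shift $t_0$ to $0$, and let $\tilde\zeta=\zeta\circ\pi$ as in the proof of Proposition \ref{prop:reg}. By that proposition, $v$ agrees near $0$ with a fixed element of $\X$.

\emph{Step 1: time differences.} For $0<s<T$ let $(w,\rho)=\delta_sU$, and write $\zeta^s=\zeta(\cdot+s)$. On $(-T,T)$,
\[
\cP(w,\rho)=\cK_{\tilde\zeta^s}w-\partial_t\big((M_{\zeta^s}-M_\zeta)v\big)-(A_{\zeta^s}-A_\zeta)v+\delta_s\big(\ell_\zeta-B_\zeta(v,v)\big).
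\]
Multiply by $\theta\in C_c^\infty(-T,T)$ and use
\[
\theta(M_{\zeta^s}-M_\zeta)=\int_0^1M'_{(1-r)\tilde\zeta+r\tilde\zeta^s}[\theta\rho]\,dr,
\]
and likewise for $A$ and $B$. Three kinds of terms arise.
\begin{itemize}
\item Terms linear in $(\theta w,\theta\rho)$. By Lemmas \ref{lem:forms} and \ref{lem:prod} and by \eqref{Best}, their $\F$-norm is at most
\[
C\big(T^{1/60}+\nu_{(-2T,2T)}(v)\big)\big(\|\theta w\|_\X+\|\theta\rho\|_\A\big).
\]
\item The commutators $\dot\theta(M_{\zeta^s}-M_0)w$ and $\dot\theta(M_{\zeta^s}-M_\zeta)v$. By Lemma \ref{lem:forms}(c), their norm in $V_{1/2}'$ is at most $C_\theta(\|w\|_0+\|\rho\|_{H^{n/2}}\|v\|_0)\le C_\theta\|\delta_sU\|_\cH$ at each time.
\item The time differences of $f$ and $g$. These are $O(s)$ in $L^2V'_{1/2}$.
\end{itemize}
Fix $T$ so small that the terms of the first kind can be absorbed. Proposition \ref{prop:lin} and \eqref{loc} then give
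\begin{equation}\label{boot}
\|\theta\delta_sv\|_\X+\|\theta\delta_s\zeta\|_\A+\|\theta\delta_sU\|_{H^{1/4}\cH}\le C_\theta\big(\|\delta_sU\|_{L^2(\operatorname{supp}\theta;\cH)}+s\big).
\end{equation}
For the third norm we used $\X\subset H^{1/4}V_{1/2}$ and $\gamma:V_{1/2}\to L^2$.

Suppose that $\delta_sU=O(s^\alpha)$ in $L^2_{\rm loc}(-T,T;\cH)$ with $0\le\alpha<1$. Then \eqref{boot} gives $\delta_s\delta_sU=O(s^{\alpha+1/4})$ in the same space. Summing the identity $\delta_{2s}=2\delta_s+\delta_s\delta_s$ over dyadic scales (Marchaud's inequality) yields $\delta_sU=O(s^{\min(\alpha+1/5,1)})$. Starting from $\alpha=0$, we reach $\alpha=1$ in five steps. By \eqref{boot}, locally $v_t\in\X$ and $\zeta_t\in\A$.

\emph{Step 2: the acceleration.} Locally we now have $v\in L^\infty V$, $v_t\in L^2V$, $\zeta_t\in L^\infty Y$ and $\zeta_{tt}\in L^2H^{1/2}$. Differentiating \eqref{abs} gives
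\[
\partial_t(M_\zeta v_t)+\gamma^*(\partial_t\gamma v_t+\Delta^2\zeta_t)=\partial_t\big(\ell_\zeta-B_\zeta(v,v)-A_\zeta v-M'_\zeta[\zeta_t]v\big).
\]
The right-hand side lies in $L^2V'$ by Lemma \ref{lem:forms}. Lemma \ref{lem:energy} shows that $U_t\in L^\infty\cH$ locally. Hence $\partial_tu\in L^\infty L^2$, $\eta_{tt}\in L^\infty L^2$ and $\eta_t\in L^\infty H^2$.

\emph{Step 3: spatial regularity.} Testing \eqref{abs} with $\cE\xi$ gives $\Delta^2\zeta\in L^\infty H^{-1/2}$. So $\eta\in L^\infty H^{7/2}$, and the domains $\Omega_{\eta(t)}$ are uniformly of class $C^{2,\alpha}$ for some $\alpha>0$. In such domains, a solution of the steady Stokes system with force in $L^q$ and boundary values in $W^{2-1/q,q}$ satisfies $(u,\nabla p)\in W^{2,q}\times L^q$, with the corresponding estimate \cite[Theorem IV.6.1]{Galdi}.

We use this first with $q=3/2$, since $(u\cdot\nabla)u\in L^\infty L^{3/2}$. The result gives $(u\cdot\nabla)u\in L^\infty L^2$, so we can use it again with $q=2$. Thus $u\in L^\infty H^2$ and $\nabla p\in L^\infty L^2$.

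The weak formulation now shows that the shell equation holds up to a multiple $c(t)j$ of $j=\bn\cdot\nu_\eta$. Integrating over $\omega$ shows that $c$ is bounded, and we absorb it into $p$. The shell equation then gives $\eta\in L^\infty H^4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loc}]
Only \eqref{energy} remains. We apply Lemma \ref{lem:energy} to the solution continued by $U^*$, and use \eqref{cancel}. It follows that the energy agrees a.e.\ with an absolutely continuous function that has the derivative claimed in \eqref{energy} for $t>0$. Its value at $0$ is $E(0)$, because $U^*$ is continuous in $\cH$. For $t>0$ the energy is continuous by Proposition \ref{prop:smooth}.
\end{proof}

\section{2D Navier--Stokes equations}\label{sec:2D}

\begin{proof}[Proof of Theorem \ref{thm:2D}]
Let $T^*<\infty$. By \eqref{energy} and Gr\"onwall's lemma, $E$ is bounded and $\varepsilon(u)\in L^2L^2$ on $[0,T^*)$. So $\eta$ is bounded in $H^2$ and Lipschitz in time with values in $L^2$. It therefore converges in $Y$ to some $\eta(T^*)$.

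If this limit satisfies \eqref{adm}, it is admissible. In a chart around it, Korn's inequality shows that we have a weak solution on $[0,T^*]$. Its weak limit at $T^*$ satisfies (D). Proposition \ref{prop:exist} then continues the solution, contrary to maximality.
\end{proof}

\subsection{Coordinates along the wall}
From now on we assume (W), so that $\eta$ is admissible exactly when $\eta>b$. The notation is independent of the previous section. Let $x=x(y)$ be arc length along $\Gamma_0$, and let
\[
z=\Big(\frac{dx}{dy}\Big)^{-1}\int_{b(y)}^sj(y,r)\,dr .
\]
The map $X:(x,z)\mapsto\Lambda(y,s)$ preserves area, and $|X_x|=1$ on $z=0$. The fluid occupies $\{0<z<h(t,x)\}$, and $\eta=N(x,h)$ for a smooth function $N$ with $N_z>0$. We have $X_z=N_z\bn$. The mean $\bar h$ is conserved. Primes denote $\partial_x$. The \emph{flat case} is $\varphi(y)=(y,0)$ with $b$ constant; then $X$ is a translation and $h=\eta-b$.

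The field $\su=(\nabla X)^{-1}u\circ X$ is solenoidal. It vanishes on $z=0$ and equals $(0,h_t)$ on $z=h$. Put
\[
q=\int_0^h\su_1\,dz,\qquad D=\iint|\nabla\su|^2,\qquad S=\int\frac{dx}h .
\]
Then $h_t=-q'$. Fix a finite $T\le T^*$. The energy bounds give
\[
\|h\|_{H^2}+\|h_t\|_{L^2}+\|\su\|_{L^2}\le R\qquad\text{on }[0,T).
\]
Constants may depend on $R$, $\bar h$ and the reference geometry, but not on $\min h$.

For solenoidal $u$ we have $2|\varepsilon(u)|^2=|\nabla u|^2-2\det\nabla u$. The integral of $2\det\nabla u$ equals $\pm\int_\omega\eta_t^2\,\bn\times\partial_y\bn$. Hence $D\in L^1(0,T)$, and in the flat case $D=2\int|\varepsilon(u)|^2$.

Integration along vertical segments gives the first estimate below. The second is Ladyzhenskaya's inequality for $\su$, extended by zero to $z<0$:
\begin{equation}\label{col}
\int\Big(\frac{q^2}{h^3}+\frac{h_t^2}h+\frac1{h^2}\int_0^h|\su|^2dz\Big)dx\lesssim D,\qquad\|\su\|_{L^4}^2\lesssim D^{1/2}.
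\end{equation}
We also need the following facts on positive functions in $H^2$, cf.\ \cite{GH,Liu}:
\begin{equation}\label{slope}
\int\frac{h'^4}{h^2}\lesssim1,\qquad|h'|\lesssim h^{1/3},\qquad 1\lesssim(\min h)^{-1/3}\lesssim S .
\end{equation}
The first follows by integrating $(h'^3/h)'=3h'^2h''/h-h'^4/h^2$ over a period. The same identity then bounds $h'^3/h$, since $h'$ has a zero. So $h^{2/3}$ is Lipschitz, and $h\lesssim\min h$ on an interval of length comparable to $(\min h)^{2/3}$. This gives the last bound.

\subsection{The multiplier}
For a small constant $\mu>0$ put
\[
l=\mu h^{3/4},\qquad|\phi|_l^2=\int(\phi^2+l^4\phi''^2).
\]
By \eqref{slope}, $|l'|\le C\mu\le\frac12$. So $l$ is comparable to $l(x)$ on $[x-l(x),x+l(x)]$. We cover the circle by such intervals with bounded overlap, and rescale the interpolation inequalities of the unit interval. This gives
\begin{equation}\label{wint}
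\sup l\phi^2+\int l^2\phi'^2\le C|\phi|_l^2 .
\end{equation}
Write $(l^4\phi)''=l^4\phi''+e(\phi)$. By \eqref{slope},
\[
l^{-4}|(l^4)'|^2\le C\mu^2l^2,\qquad l^{-4}|(l^4)''|^2\le C\mu^4\Big(\frac{h'^4}h+hh''^2\Big)\le C\mu^3(1+l\,h''^2).
\]
Together with \eqref{wint} this yields
\begin{equation}\label{eerr}
\int l^{-4}e(\phi)^2\le C\mu^2|\phi|_l^2 .
\end{equation}
The constants in \eqref{wint} and \eqref{eerr} do not depend on $\mu$. We fix $\mu$, in terms of $R$ and the geometry, so small that the two terms of size $C\mu$ below can be absorbed. All other constants may depend on $\mu$.

For $t>0$ the solution is strong. Let $w$ be the periodic solution, given by the Lax--Milgram lemma, of
\begin{equation}\label{mult}
w+(l^4w'')''=h'.
\end{equation}
Put $r=h'-w$ and $G=|w''|_l^2$. Both $w$ and $r$ have mean zero.

\begin{lemma}\label{lem:mult}
We have $\|w\|_{H^1}+\|r\|_{H^1}\lesssim1$, $\ \|w'\|_{L^\infty}^2+\int r^2/h^3\lesssim G$, and
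\[
\sup\frac{h'^2}h\lesssim G^{1/2},\qquad\sup\frac{w^2}h\lesssim\min(G,G^{1/2}),\qquad|w_t|_l^2\lesssim D+G .
\]
\end{lemma}

\begin{proof}
Testing \eqref{mult} with $-w''$ gives $|w'|_l^2+4\int l^3l'w''w'''=\int h''w'$. By \eqref{wint}, the second term is at most $C\mu|w'|_l^2$ in modulus. This proves the $H^1$-bounds. Next, $\|w'\|_{L^\infty}\lesssim\|w''\|_{L^2}$, and the bound on $r=l^4w''''+e(w'')$ follows from \eqref{eerr}.

Since $r$ has a zero,
\[
\sup\frac{r^2}h\le\int\Big(\frac{2|rr'|}h+\frac{r^2|h'|}{h^2}\Big)\lesssim\Big(\int\frac{r^2}{h^3}\Big)^{1/2}\Big(\|r'\|_{L^2}+\|r\|_{L^\infty}\Big(\int\frac{h'^2}h\Big)^{1/2}\Big)\lesssim G^{1/2}.
\]
At a positive maximum of $w^2/h$ we have $2w'h=wh'$, that is, $w^2/h=2w'-wr/h$. Hence $\sup w^2/h\le4\|w'\|_{L^\infty}+\sup r^2/h\lesssim G^{1/2}$. The bound for $h'=w+r$ follows.

If $G$ is below a small constant, then $\|h'\|_{L^2}\lesssim G^{1/2}$ forces $h\ge\bar h/2$, and so $\sup w^2/h\lesssim G$. Otherwise $G^{1/2}\lesssim G$.

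Finally, differentiate \eqref{mult} in time and use $h_t'=-q''$:
\[
w_t+(l^4w_t'')''=-\big(q+(l^4)_tw''\big)''.
\]
Testing with $w_t$, and using \eqref{col} and \eqref{wint}, we obtain
\[
|w_t|_l^2\lesssim\int\Big(\frac{q^2}{h^3}+h\,h_t^2w''^2\Big)\lesssim D+\|h_t\|_{L^2}^2\sup l\,w''^2\lesssim D+G .\qedhere
\]
\end{proof}

\subsection{The distance estimate}

\begin{proposition}\label{prop:dist}
There are a function $K$ with $|K|\lesssim S^{1/2}$ and a constant $C_1\geq0$, which is zero in the flat case, such that on $(0,T)$
\[
\frac d{dt}(6S+K)\le C\big(D+C_1+\|f\|_{L^2}+\|g\|_{L^2}\big)S .
\]
\end{proposition}

\begin{proof}
Following \cite{GH}, let $\psi=w\,\beta(z/h)$ with $\beta(a)=3a^2-2a^3$, and let $\phi=(\psi_z,-\psi_x)$. Then $\phi=0$ on $z=0$ and $\phi=(0,-w')$ on $z=h$. So $\Phi=(\nabla X\,\phi)\circ X^{-1}$ and $\xi=-N_zw'$ form a test pair on compact subintervals of $(0,T)$. With $K=\int_{\Omega_\eta}u\cdot\Phi+\int_\omega\eta_t\xi$, the weak formulation gives
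\begin{multline}\label{test}
\frac{dK}{dt}+2\int\varepsilon(u):\varepsilon(\Phi)+\int_\omega\partial_y^2\eta\,\partial_y^2\xi\\
=\int u\cdot\partial_t\Phi+\int u\otimes u:\nabla\Phi+\int_\omega\eta_t\xi_t+\int f\cdot\Phi+\int_\omega g\xi .
\end{multline}
Since $h$ and $h'$ are bounded, direct differentiation and Lemma \ref{lem:mult} give
\begin{equation}\label{phi}
\begin{aligned}
\|\phi\|_{L^2}^2+\|z\psi_{zz}\|_{L^2}^2&\lesssim\int\Big(\frac{w^2}h+w'^2\Big)\lesssim\min(G,S),\\
\|\partial_x\phi\|_{L^2}^2&\lesssim\int\Big(\frac{w'^2}h+\frac{w^2h'^2}{h^3}+w''^2+\frac{w^2h''^2}h\Big)\lesssim GS .
\end{aligned}
\end{equation}
In particular $|K|\lesssim S^{1/2}$, and the two force terms are at most $C(\|f\|_{L^2}+\|g\|_{L^2})S$.

\emph{Step 1: the viscous term.} Recall that $\partial_z\phi_2=-\partial_x\phi_1$ and $\partial_z\su_2=-\partial_x\su_1$. Moreover, $X_x\perp\nabla z$ and $|\nabla z|=|X_x|$. Therefore
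\[
2\varepsilon(u):\varepsilon(\Phi)=|X_x|^4\,\partial_z\su_1\,\psi_{zz}+L\,\partial_z\phi_1+O\big((|\nabla\su|+|\su|)(|\partial_x\phi|+|\phi|)\big),
\]
where $L$ is a linear combination of the components of $\partial_x\su$ and $\su$, with smooth coefficients.

The function $\phi_1$ vanishes on both boundaries. So for smooth $a$ we have
\[
\iint\partial_x\su_i\,\partial_z(a\phi_1)=\iint\partial_z\su_i\,\partial_x(a\phi_1),\qquad \iint a\su_i\,\partial_z\phi_1=-\iint\partial_z(a\su_i)\,\phi_1 .
\]
By \eqref{phi}, the term with $L$ thus contributes $O((DGS)^{1/2})$. The same bound holds for the last term, and for the error made in replacing $|X_x|^4=1+O(z)$ by $1$. Since $\psi_{zzz}=-12w/h^3$, what remains is
\[
\iint\partial_z\su_1\,\psi_{zz}=12\int\frac{qw}{h^3}=12\int\frac{qh'}{h^3}-12\int\frac{qr}{h^3}=6\frac{dS}{dt}+O\big((DG)^{1/2}\big).
\]

\emph{Step 2: the elastic term.} The chain rule gives
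\[
\partial_y^2\eta=k_1h''+k_0,\qquad\partial_y^2\xi=-k_1w'''+k_2w''+(k_3+k_4h'')w' .
\]
Here $k_1=(dx/dy)^2N_z$ is a smooth positive function of $(x,h)$, and the other $k_i$ are smooth functions of $(x,h,h')$. Put $k=k_1^2\,dy/dx$, so that $k\approx1$ and $\|k\|_{H^2}\lesssim1$. We integrate the term $k_0k_1w'''$ by parts once, and use $\|w''\|_{L^2}+\|w'\|_{L^\infty}\lesssim G^{1/2}$. This gives
\[
\int_\omega\partial_y^2\eta\,\partial_y^2\xi\,dy=-\int kh''w'''+O(G^{1/2})=\int k\,(w+r)\,w''''+O(G^{1/2}).
\]
In the last step we used $\int k'h'w'''=-\int(k'h')'w''$. Next, $\int kww''''=\int kw''^2+O(G^{1/2})$, and by \eqref{eerr}
\[
\int krw''''=\int kl^4w''''^2+\int k\,e(w'')w''''\ge\int kl^4w''''^2-C\mu G .
\]
Hence the elastic term is at least $cG-C_1$ with $c>0$. In the flat case $k=1$ and all terms $O(G^{1/2})$ are absent, so $C_1=0$.

\emph{Step 3: inertia and convection.} There are smooth functions $k_5,k_6$ of $(x,h)$ such that
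\[
\int_\omega\eta_t\xi_t\,dy=-\int k_5h_tw_t'+\int k_6h_t^2w'=-\int q\,(k_5w_t')'+\int k_6h_t^2w'.
\]
By \eqref{col}, \eqref{wint} and Lemma \ref{lem:mult}, this is $O(D+(DG)^{1/2})$. Here we used $\|h_t\|_{L^2}^2\lesssim D^{1/2}$.

For the fluid we have $\int u\cdot\partial_t\Phi=\iint(\nabla X^{\top}\nabla X\,\su)\cdot(\psi_{tz},-\psi_{tx})$. We integrate by parts in space. On $z=h$ we have $\psi_t=w_t$ and $|\su|=|h_t|$, while
\[
\|\psi_t\|_{L^2}^2\lesssim\int\Big(w_t^2+\frac{w^2h_t^2}h\Big)\lesssim D+G .
\]
Hence
\[
\Big|\int u\cdot\partial_t\Phi\Big|\lesssim D^{1/2}\|\psi_t\|_{L^2}+\|h_t\|_{L^2}\|w_t\|_{L^2}\lesssim D+(DG)^{1/2}.
\]
Finally, $|\psi_{zz}|\lesssim h^{-2}$. So \eqref{col} and \eqref{phi} give
\[
\Big|\int u\otimes u:\nabla\Phi\Big|\lesssim\iint\frac{|\su|^2}{h^2}+\|\su\|_{L^4}^2\big(\|\partial_x\phi\|_{L^2}+\|\phi\|_{L^2}\big)\lesssim D+(DGS)^{1/2}.
\]

We insert these estimates in \eqref{test}. The claim follows from $S\gtrsim1$ and $C(DGS)^{1/2}\le cG+C'DS$.
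\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wall}]
For a suitable constant $C_0$ we have $6S+K+C_0\approx S$. Apply Gr\"onwall's lemma on $[t_0,t]$ and let $t_0\to0$, using that $h$ is continuous and $h(0)>0$. We find
\begin{equation}\label{Sbound}
S(t)\le CS(0)\exp\Big(C\int_0^t\big(D+C_1+\|f\|_{L^2}+\|g\|_{L^2}\big)\Big),\qquad t<T .
\end{equation}
If $T^*$ were finite, we could take $T=T^*$. By \eqref{slope}, $\min h$ would then stay away from zero, contrary to Theorem \ref{thm:2D}. Hence $T^*=\infty$.

In the unforced flat case, $R$ depends only on $E(0)$ and $\bar h$. Moreover, $C_1=0$ and $\int_0^\infty D\le E(0)$. So \eqref{Sbound} gives $S(t)\le CS(0)$ for all $t\ge0$, and \eqref{slope} gives the lower bound for $h$.

It remains to prove the decay; constants may now depend on that lower bound. We use \eqref{test} again, with $w$ replaced by the mean-free function $w_1$ that satisfies $w_1'=\bar h-h$. Then $\xi=h-\bar h$, and $\partial_tw_1$ is the mean-free part of $q$. Thus $\|\Phi\|_{H^1}\lesssim\|h''\|_{L^2}$ and $\|\psi_t\|_{L^2}+\|\partial_tw_1\|_{L^2}\lesssim D^{1/2}$. Estimating the terms as in Step 3, we see that the corresponding function $K_1$ satisfies
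\[
|K_1|\le CE,\qquad\frac{dK_1}{dt}+\frac12\|h''\|_{L^2}^2\le CD .
\]
Also $dE/dt=-D$ and $E\lesssim D+\|h''\|_{L^2}^2$. For small $\epsilon>0$, the function $E+\epsilon K_1$ is therefore comparable to $E$ and satisfies $\frac d{dt}(E+\epsilon K_1)\le-c(E+\epsilon K_1)$.
\end{proof}

\end{document}
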